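# The formal Kaneko–Zagier conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the algebra of formal finite multiple zeta values is isomorphic to the algebra of formal multiple zeta values modulo $\zeta(2)$. The proof writes every linearized solution of the finite relations as a second derivative of a cyclic word, and then applies a telescoping identity. The same tools answer Jarossay's question on adjoint double shuffle relations, in Anzawa's formulation. They also show that the finite double shuffle relations and Hoffman's relation generate the whole extended double shuffle ideal.

## 1. Introduction

Let $\mathfrak h=\mathbb Q\langle x,y\rangle$, $\mathfrak h^1=\mathbb Q\oplus\mathfrak hy$ and $\mathfrak h^0=\mathbb Q\oplus x\mathfrak hy$. Put $z_k=x^{k-1}y$, and identify the index $(k_1,\dots,k_l)$ with $w=z_{k_1}\cdots z_{k_l}$. Write $\bar w=z_{k_l}\cdots z_{k_1}$. The weight $|w|$ of a word is its length, and its depth is its number of $y$'s. Words are orthonormal for a pairing $\langle\,,\rangle$.

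We write $ш$ for the shuffle product and $*$ for the harmonic product on $\mathfrak h^1$. The coproduct dual to $*$ is the concatenation homomorphism $\Delta$ given by $\Delta z_k=\sum_{i+j=k}z_i\otimes z_j$, where $z_0=1$.

**Formal multiple zeta values.** The algebra $\mathcal Z^f$ is generated by symbols $\zeta(w)$, subject to the *extended double shuffle relations* [IKZ, Ra]. These say that $\zeta$ is a shuffle homomorphism on $\mathfrak h$, that $\zeta(x)=\zeta(y)=0$, and that $\Gamma(y)\Phi^1$ is group-like for $\Delta$, where
$$\Phi^1=\sum_{w\in\mathfrak h^1}\zeta(w)w,\qquad \Gamma(y)=\exp\sum_{n\ge2}\frac{(-1)^{n-1}}n\zeta(n)y^n .$$
Put $\overline{\mathcal Z}{}^f=\mathcal Z^f/(\zeta(2))$. This is the coordinate ring of Racinet's group $\mathrm{DMR}_0$. It contains the symmetric values
$$\zeta_{\mathcal S}(k_1,\dots,k_l)=\sum_{j=0}^l(-1)^{k_1+\dots+k_j}\zeta(k_j,\dots,k_1)\,\zeta(k_{j+1},\dots,k_l).$$

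**Formal finite multiple zeta values.** The finite multiple zeta values are the families $\big(\sum_{p>n_1>\dots>n_l>0}n_1^{-k_1}\cdots n_l^{-k_l}\bmod p\big)_p$ in $\prod_p\mathbb F_p/\bigoplus_p\mathbb F_p$. They satisfy the harmonic product formula and the *linear shuffle relations*
$$u\,ш\,v=(-1)^{|u|}\,\bar u\,v\qquad(u,v\text{ words in }\mathfrak h^1,\text{ possibly empty}).\tag{1}$$
Kaneko and Zagier [KZ] conjecture that these give all relations. They also conjecture that finite values correspond isomorphically to real symmetric values modulo $\zeta(2)$.

Following Bachmann and Risan [BR], let $\mathcal Z^f_{\mathcal A}$ be the quotient of $(\mathfrak h^1,*)$ by the ideal generated by (1). The *formal Kaneko–Zagier conjecture* is the first assertion of our main theorem.

**Theorem A.** *The map $w\mapsto\zeta_{\mathcal S}(w)$ is an isomorphism of graded algebras*
$$\mathcal Z^f_{\mathcal A}\xrightarrow{\ \sim\ }\mathcal Z^f/(\zeta(2)).$$
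*Modulo products, it identifies the span of the finite values of depth $\le d+1$ with the span of the multiple zeta values of depth $\le d$.*

Surjectivity is the formal version of Yasuda's theorem [Y]. The new statement is injectivity. Bachmann and Risan obtained results in depth at most four, and state that global injectivity is open.

The recent proofs of the Deligne–Drinfeld conjecture [O, Hi], and Seki's application to finite values [S], concern the associator or confluence relations. Those are a priori stronger than the double shuffle relations, and we do not use them.

Theorem A has three immediate consequences.

- $\mathcal Z^f_{\mathcal A}$ is a polynomial algebra.
- Every relation among symmetric values that follows from extended double shuffle and $\zeta(2)=0$ already follows from $*$ and (1). It therefore holds for finite values, with no $p$-adic theory needed.
- The product $*$ and (1) give all relations among real symmetric values if and only if extended double shuffle gives all relations among real multiple zeta values modulo $\zeta(2)$.

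**Adjoint double shuffle.** For a series $\Psi$, put
$$\Psi_\#=\sum_{m\ge0}\ \sum_{w\in\mathfrak h^1}\langle\Psi,x^myw\rangle\,T^mw .$$
For a commutative $\mathbb Q$-algebra $\Bbbk$, let $\mathrm{AdDMR}_0(\Bbbk)$ be the set of series $\Psi=\Phi^{-1}y\Phi$ such that $\Phi$ is shuffle group-like, $\Psi-y$ has no terms of weight $<4$, and $\Psi_\#$ is group-like for $\Delta$.

Jarossay [J] showed that $\Phi\mapsto\Phi^{-1}y\Phi$ embeds $\mathrm{DMR}_0$ in $\mathrm{AdDMR}_0$, and asked whether it is onto. We use Anzawa's corrected formulation of this question. Anzawa [A] proved surjectivity after imposing additional "adjoint reduction relations", and left the question itself open.

**Theorem B.** *The map $\mathrm{DMR}_0(\Bbbk)\to\mathrm{AdDMR}_0(\Bbbk)$ is bijective for every commutative $\mathbb Q$-algebra $\Bbbk$.*

**Hoffman's relation.** It has been expected since [MJPO] that Hoffman's relation is the only regularized relation needed; see also [B, §2.5]. Ihara, Kaneko and Zagier [IKZ] showed that it suffices to add to the finite double shuffle relations the derivation relations $\zeta(\partial_mv)=0$ for all $m\ge1$. Hoffman's relation is the case $m=1$.

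**Theorem C.** *The kernel of $(\mathfrak h^0,ш)\to\mathcal Z^f$ is generated as an ideal by the elements $u\,ш\,v-u*v$ and $y\,ш\,v-y*v$, with $u,v\in x\mathfrak hy$.*

All three theorems compare ideals of relations. We do not claim that any of these ideals contains all relations among the actual numbers.

**Method.** Hoffman and Ohno [HO] express their cyclic sum formula as a comparison of the two cyclic derivatives of a cyclic word. They prove it by inserting a kernel $1/(n_1-n_{l+1})$, which makes the effect of a rotation telescope. Our argument has a formal resemblance to theirs, but concerns *solutions* of the relations. Section 4 constructs a cyclic word from a solution of the finite relations. Section 5 uses the kernel $(s-x)^{-1}$ to show that a cyclic derivative of this word solves the double shuffle equations.

## 2. Preliminaries

### Reduction to tangent spaces

The *tangent space* of a connected graded commutative algebra with augmentation ideal $\mathfrak m$ is the graded dual of $\mathfrak m/\mathfrak m^2$. All our algebras are finite-dimensional in each weight.

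We use Racinet's theorem [Ra, Theorem I and its corollaries]: *$\mathcal Z^f$ and $\overline{\mathcal Z}{}^f$ are polynomial algebras on homogeneous generators.*

**Lemma 1.** *Let $\alpha:A\to B$ be a homomorphism of such algebras, with $B$ polynomial on homogeneous generators. If $\alpha$ induces a bijection of tangent spaces, then it is an isomorphism.*

*Proof.* By the graded Nakayama lemma, $\alpha$ is onto. Lifting the generators of $B$ gives a section $B\to A$. This section is onto by the same lemma. ∎

### Notation and standard facts

"Primitive" always refers to $\Delta$. "Lie" means a Lie polynomial in $x,y$, that is, an element without constant term that is orthogonal to all shuffles of two nonempty words [Rt].

For $f$ without constant term, write
$$f=x\,L_xf+y\,L_yf=(R_xf)\,x+(R_yf)\,y,\qquad L=L_x+L_y,\quad R=R_x+R_y .$$
With $e=x+y$ we have $\langle Lf,v\rangle=\langle f,ev\rangle$ and $\langle Rf,v\rangle=\langle f,ve\rangle$.

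Let $f^{\rm r}$ be the letter-by-letter reversal of $f$, so that $\overline{by}=b^{\rm r}y$. Let $\sigma$ be the involutive automorphism $x\mapsto x-y$, $y\mapsto-y$, and put $f^\dagger=\sigma(f^{\rm r})$. Note that $L\sigma=-\sigma L_y$.

A Lie polynomial $\psi$ of degree $n$ satisfies $\psi^{\rm r}=(-1)^{n-1}\psi$. In any alphabet, for a letter $c$ and words $\alpha,\beta$, it also satisfies
$$\langle\psi,\alpha c\beta\rangle=(-1)^{|\alpha|}\langle\psi,c\,(\alpha^{\rm r}\,ш\,\beta)\rangle.\tag{2}$$
In the multilinear case this is checked on the basis $[\dots[[c,b_1],b_2],\dots,b_{n-1}]$. The general case follows by polarization.

The series
$$Y(s)=1+\sum_{k\ge1}z_ks^{-k}=1+(s-x)^{-1}y$$
satisfies $\Delta Y=Y\otimes Y$ and $Y^{-1}=\sigma Y$. So the antipode of $\Delta$ sends $by$ to $-b^\dagger y$, and
$$by\text{ primitive}\ \Longrightarrow\ b^\dagger=b.\tag{3}$$

For $f\in\mathfrak h$, let $f(s)$ be the result of substituting $x-s$ for $x$. This substitution fixes Lie polynomials of degree $\ge2$. It commutes with $\Delta$, because it sends $Y(t)$ to $Y(t+s)$.

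The tangent space of $\overline{\mathcal Z}{}^f$ is the double shuffle Lie algebra $\bigoplus\mathfrak d_n$. Here $\mathfrak d_1=\mathfrak d_2=0$, and for $n\ge3$
$$\mathfrak d_n=\{\psi\text{ Lie of degree }n:\ (R_y\psi)y+cy^n\text{ is primitive for some }c\in\mathbb Q\}.$$
The constant is necessarily the usual one, $c=(-1)^{n-1}\langle\psi,z_n\rangle/n$. Indeed, Newton's identity gives $y^n\equiv(-1)^{n-1}z_n/n$ modulo harmonic products.

**Lemma 2.** *Let $F$ be a free associative algebra and $c$ one of its letters. The centralizer of $c\otimes1+1\otimes c$ in $F\otimes F$ is $\mathbb Q[c]\otimes\mathbb Q[c]$.*

*Proof.* Decompose $F\otimes F$ according to the two sequences of letters other than $c$, say of lengths $p$ and $q$. Recording the exponents of $c$ identifies each summand with $\mathbb Q[t_0,\dots,t_p,t'_0,\dots,t'_q]$. The commutator acts as multiplication by $t_0-t_p+t'_0-t'_q$. This is injective unless $p=q=0$. ∎

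Part (b) of the next lemma is known. It goes back to Ecalle, Schneps and Enriquez–Furusho; see [Re]. We follow Ren's double antipode argument [Re], but keep track of the error term.

**Lemma 3.** *Let $\psi$ be Lie of degree $n\ge3$. Put $a=R_y\psi$ and $D=a-a^\dagger$.*

*(a) For every word $v$, we have $\langle(R-L)\psi,vy\rangle=-\langle D,\ ev+e\,ш\,v\rangle$.*

*(b) If $\psi\in\mathfrak d_n$, then $L\psi=R\psi$.*

*Proof.* Put $\varepsilon=(-1)^{n-1}$, and consider the Lie polynomial $\Omega=[x,\psi]+\varepsilon[x-y,\sigma\psi]$. Since $L_y\psi=\varepsilon a^{\rm r}$, we find
$$LR_y\Omega=a+\varepsilon L\sigma\psi=D,\qquad LR\,\Omega=(R-L)\psi .$$
Pairing $\Omega$ with $e\,ш\,(evy)=eevy+e(e\,ш\,v)y+evye$ gives (a).

If $\psi\in\mathfrak d_n$, then (3) gives $D=c'y^{n-1}$ for some $c'$. So $\langle\Omega,evy\rangle=c'$ for every word $v$ of length $n-1$ in the letters $e,y$. Pairing $\Omega$ with $ey\,ш\,ey^{n-2}$ gives $c'=0$.

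Thus $\Omega$ is orthogonal to $e\mathfrak hy$. This space generates the shuffle algebra together with $e$ and $y$. Hence $\Omega=0$, which gives (b). ∎

## 3. The comparison map

We recall why the map in Theorem A is well defined (compare [KZ, BR]).

Let $\iota$ be the anti-automorphism of $\mathfrak h^1$ with $\iota z_k=(-1)^kz_k$. It commutes with $\Delta$, and $\sum\zeta_{\mathcal S}(w)w=\iota(\Phi^1)\Phi^1$. Euler's relation $\zeta(2k)\in\mathbb Q\,\zeta(2)^k$ holds in $\mathcal Z^f$ [GKZ], so $\Gamma(-y)\Gamma(y)=1$ over $\overline{\mathcal Z}{}^f$. Therefore
$$\iota(\Phi^1)\Phi^1=\iota(\Gamma\Phi^1)\,\Gamma\Phi^1$$
is group-like. This is the harmonic product formula for $\zeta_{\mathcal S}$.

Next, for any Lie series $\Psi$, taking $\alpha=u^{\rm r}$, $c=y$, $\beta=v$ in (2) shows that
$$w\mapsto\langle\Psi,yw\rangle\ \text{ satisfies the relations (1).}\tag{4}$$
If $\Phi=\sum\zeta(w)w$, summed over all words, then $\zeta_{\mathcal S}(w)=\langle\Phi^{-1}y\Phi,yw\rangle$. So $\zeta_{\mathcal S}$ satisfies (1).

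The tangent space of $\mathcal Z^f_{\mathcal A}$ in weight $n$ is
$$\mathfrak f_n=\{\varphi\in\mathfrak h\text{ of degree }n-1:\ \varphi y\text{ is primitive and }\langle\varphi y,\cdot\rangle\text{ satisfies (1)}\}.$$
The cases $(u,v)=(y,1)$ and $(y,y)$ of (1), together with $y*y=2y^2+z_2$, give $\mathfrak f_1=\mathfrak f_2=0$.

Modulo products, $\zeta_{\mathcal S}(w)\equiv\zeta(w)+(-1)^n\zeta(\bar w)$. So the tangent map is
$$\kappa:\mathfrak d_n\to\mathfrak f_n,\qquad\kappa(\psi)=(R_y-L_y)\psi=L_yR_y[y,\psi].$$

**Proposition 4.** *Let $0\ne\psi\in\mathfrak d_n$, and let $\psi'$ be its component of lowest depth $d$. Then $L_y\psi'=R_y\psi'$, and $\kappa(\psi)y$ has lowest depth exactly $d+1$. In particular, $\kappa$ is injective.*

*Proof.* The first claim is the depth $d-1$ part of $L\psi=R\psi$. The same equation gives $\kappa(\psi)=(L_x-R_x)\psi$.

If $(L_x-R_x)\psi'$ were zero, then $\psi'$ would be invariant under rotation of words. But $\psi'$ is a sum of commutators, so the sum of its $n$ rotations is zero. This would force $\psi'=0$. ∎

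The next two sections prove that $\kappa$ is surjective.

## 4. Constructing the cyclic word

**Proposition 5.** *Let $n\ge3$ and $\varphi\in\mathfrak f_n$. There is a rotation-invariant $C\in\mathfrak h$ of degree $n+1$ such that $L_xC$ and $L_yC$ are Lie and*
$$\varphi=(L_xR_y-L_yR_x)\,C .$$

Up to the factor $n+1$, the elements $L_xC=R_xC$ and $L_yC=R_yC$ are the two cyclic derivatives of $C$.

*Proof.* **Step 1: cyclic Lie words.** Let $I=\{1,\dots,n+1\}$. Let $\mathcal T$ be the space of functions $\tau$ on the cyclic orderings of $I$ such that, for each $j$, the sum $\sum_w\tau(wj)\,w$ is a Lie polynomial in the letters $I\setminus\{j\}$. This is the space of Lie trees of Drinfeld and Kontsevich.

The condition for one $j$ implies it for all $j$. Indeed, $A[B,B']$ and $[A,B]B'$ agree as cyclic words, so a bracket can be re-rooted at any letter.

Hence, for $i\ne j$, the values $\tau(iwj)$ can be prescribed freely, where $w$ runs over the orderings of $I\setminus\{i,j\}$. By (2) they determine $\tau$ through
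$$\tau(\alpha\,i\,\beta\,j)=(-1)^{|\alpha|}\,\tau\big(i\,(\alpha^{\rm r}\,ш\,\beta)\,j\big).\tag{5}$$

**Step 2: a complex.** Let $V=\mathbb Qx\oplus\mathbb Qy$. Take anticommuting symbols $\theta_i$ for $i\in I$, and write $\theta_J$ for their ordered product over $J\subset I$. Put
$$K^p=\bigoplus_{|J|=p}\mathcal T\otimes V^{\otimes(I\setminus J)}\,\theta_J .$$
For $\lambda\in V^*$ let $d_\lambda=\sum_i\theta_i\lambda_i$. Here $\lambda_i$ contracts the $i$-th tensor factor with $\lambda$, and is zero if that factor is absent. The operator $d_\lambda$ is linear in $\lambda$, has square zero, and commutes with permutations of $I$.

The complex $(K,d_\lambda)$ is $\mathcal T$ tensored with $n+1$ copies of the two-term complex $\lambda:V\to\mathbb Q$. So for $\lambda\neq0$ it is exact in positive degrees.

Write $d_x,d_y$ for the differentials of the dual basis $x^*,y^*$. The map $x^*+ty^*:V[t]\to\mathbb Q[t]$ is split surjective. So $(K[t],d_x+td_y)$ is also exact in positive degrees.

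**Step 3: the relations (1) are a cocycle condition.** For a sequence $w$ of $n-1$ distinct elements of $I$, let $\varphi[w]$ be the tensor $\varphi$ with its successive factors placed in the positions listed by $w$. Define $p_{ij}\in\mathcal T\otimes V^{\otimes(I\setminus\{i,j\})}$ by
$$p_{ij}(iwj)=\varphi[w].$$
The case $v=1$ of (1) gives $\varphi^{\rm r}=(-1)^n\varphi$. By (5),
$$p_{ji}(iwj)=(-1)^{n-1}\varphi[w^{\rm r}]=-\varphi[w].$$
Hence $p_{ji}=-p_{ij}$, and $P=\sum_{i<j}p_{ij}\theta_i\theta_j\in K^2$ is invariant under permutations of $I$.

The coefficient of $\theta_i\theta_j\theta_k$ in $d_yP$ is $y_k^*p_{ij}-y_i^*p_{kj}+y_j^*p_{ki}$. It is determined by its values on the cyclic orderings $i\alpha k\beta j$. Pair such a value with an assignment of letters $x,y$ to the remaining positions, which turns $\alpha,\beta$ into words $A,B$. By (5), the result is
$$\langle\varphi,AyB\rangle+(-1)^{|A|}\langle\varphi,A^{\rm r}y\,ш\,B\rangle+(-1)^{|A|}\langle\varphi,A^{\rm r}\,ш\,By\rangle .$$
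With $u=A^{\rm r}y$ and $v=By$, this equals
$$\langle\varphi y,\ \bar uv-(-1)^{|u|}u\,ш\,v\rangle=0 .$$
Thus $d_yP=0$.

**Step 4: a second cocycle condition.** By (3) we have $\varphi^\dagger=\varphi$, so $\sigma\varphi=(-1)^n\varphi$. Let $\sigma$ act on $K$ through $V$. Then $\sigma P=\pm P$ and $d_\lambda\sigma=\sigma d_{\lambda\circ\sigma}$. Since $y^*\circ\sigma=-x^*-y^*$, we get $(d_x+d_y)P=0$. Hence $d_xP=0$.

**Step 5: integrating twice.** We now have $(d_x+td_y)P=0$. So $P=(d_x+td_y)q(t)$ for some $q(t)\in K^1[t]$. We may assume $P\ne0$. Choose $q$ of least degree $m$.

Its leading coefficient satisfies $d_yq_m=0$, so $q_m=d_yh$ with $h\in K^0$. If $m\ge1$, then $q-t^{m-1}(d_x+td_y)h$ is a solution of smaller degree. Hence $m=0$, and
$$P=d_xd_yh .$$
By averaging, we may take $h$ invariant under permutations of $I$.

Put $C=h(1\,2\cdots(n+1))\in V^{\otimes(n+1)}$. By invariance, $h(w)=C[w]$ for every ordering $w$ of $I$. Since $h$ depends only on the cyclic ordering, $C$ is rotation-invariant.

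The definition of $\mathcal T$ gives $\langle C,(A\,ш\,B)c\rangle=0$ for all letters $c$ and nonempty words $A,B$. So both cyclic derivatives of $C$ are Lie.

Finally, $p_{ij}=(x_i^*y_j^*-y_i^*x_j^*)h$. Evaluating at $iwj$ gives the formula for $\varphi$. ∎

**Corollary 6.** *For $n\ge3$, every $\varphi\in\mathfrak f_n$ equals $(R_y-L_y)\psi$ for some Lie polynomial $\psi$ of degree $n$ with $L\psi=R\psi$.*

*Proof.* Take $\psi=LC=RC$. Then $L\psi=LRC=R\psi$, and
$$(R_y-L_y)\psi=(LR_y-L_yR)C=\varphi .\qquad∎$$

For example, let $C=xxyy+xyyx+yyxx+yxxy-2xyxy-2yxyx$. Then $\varphi=3[x,y]$, and $\psi=[x,[x,y]]+[[x,y],y]$ is the generator of $\mathfrak d_3$.

## 5. The telescoping argument

**Proposition 7.** *Let $\psi$ be Lie of degree $n\ge3$. Suppose that $L\psi=R\psi$ and that $\big((R_y-L_y)\psi\big)y$ is primitive. Then $\psi\in\mathfrak d_n$.*

Anzawa [A] reaches this conclusion assuming that every $T$-coefficient of $[y,\psi]_\#$ is primitive. Here only the coefficient of $T^0$ is available.

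*Proof.* Put $f=(R_y\psi)y$ and $g=(L_y\psi)y$. Their difference is primitive, so they have the same defect
$$\delta=\Delta f-f\otimes1-1\otimes f=\Delta g-g\otimes1-1\otimes g .$$
The translates $f(s)$ and $g(s)$ then have defect $\delta(s)$, which is a polynomial in $s$. We compute with Laurent series in $s^{-1}$.

**Step 1: moving $Y$ from one end to the other.** Since $\psi(s)=\psi$,
$$\psi=(R_x\psi)(s)\,(x-s)+f(s)=(x-s)\,(L_x\psi)(s)+y\,(L_y\psi)(s).$$
Multiplying by the kernel $(s-x)^{-1}$, on the right and on the left respectively, gives
$$f(s)Y(s)=(R\psi)(s)\,y+\psi\,(s-x)^{-1}y,$$
$$Y(s)g(s)=(L\psi)(s)\,y+(s-x)^{-1}\psi\,y .$$
The polynomial parts agree because $L\psi=R\psi$. Therefore
$$U:=Y(s)g(s)-f(s)Y(s)=[(s-x)^{-1},\psi]\,y=O(s^{-2}).$$
Put $\mathbb Y=Y\otimes Y$. Applying $\Delta$ gives $\Delta U=U\otimes Y+Y\otimes U+[\mathbb Y,\delta(s)]$. Hence
$$[\mathbb Y,\delta(s)]=O(s^{-2}).\tag{6}$$

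**Step 2: $\delta$ lies in $\mathbb Q[y]\otimes\mathbb Q[y]$.** We have $\mathbb Y=1+(y\otimes1+1\otimes y)s^{-1}+\cdots$. So Lemma 2 gives the following.

> (∗) If a polynomial $E(s)$ satisfies $[\mathbb Y,E(s)]=O(s^{-2})$, then its leading coefficient lies in $\mathbb Q[y]\otimes\mathbb Q[y]$.

Suppose that $\delta(s)$ has degree $m\ge1$. By (6) and (∗), its leading coefficient is $\delta_m=p(y\otimes1,1\otimes y)$, with $p$ homogeneous of degree $n-m$. The series
$$G=s^n\,p\big((Y-1)\otimes1,\ 1\otimes(Y-1)\big)=\delta_ms^m+\cdots$$
commutes with $\mathbb Y$. Its polynomial part $G_+$ therefore satisfies
$$[\mathbb Y,G_+]=-[\mathbb Y-1,\,G-G_+]=O(s^{-2}).$$
So (∗) applies to $E=\delta(s)-G_+$, which has degree at most $m-1$. Its coefficient $E_{m-1}$ thus lies in $\mathbb Q[y]\otimes\mathbb Q[y]$.

Let $\partial_x$ be the derivation $x\mapsto1$, $y\mapsto0$, acting on both tensor factors, and put $\nabla=d/ds+\partial_x$. Then $\nabla$ kills $Y$ and $\delta(s)$, and $\nabla G=nG/s$.

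Since $m\ge1$, the coefficient of $s^{m-1}$ in $\nabla E=-\nabla G_+$ is $-n\delta_m$. That coefficient also equals $\partial_xE_{m-1}=0$. This is a contradiction.

So $\delta(s)=\delta$ is constant in $s$, and (∗) gives $\delta\in\mathbb Q[y]\otimes\mathbb Q[y]$.

**Step 3.** Write
$$\delta=\sum_{0<i<n}c_i\binom ni\,y^i\otimes y^{n-i}.$$
Coassociativity of $\Delta$ gives $c_{i+j}=c_i$ whenever $i,j\ge1$ and $i+j<n$. So all the $c_i$ equal one constant $c$, and $f-cy^n$ is primitive. ∎

**Proof of Theorem A.** The map $\kappa$ is injective by Proposition 4. It is surjective by Corollary 6 and Proposition 7. Lemma 1 and Racinet's theorem now give the isomorphism. The statement about depth is dual to the one in Proposition 4. ∎

## 6. Proof of Theorem B

In this section we encode the word $x^{a_0}y\,x^{a_1}\cdots y\,x^{a_d}$ as the monomial $t_0^{a_0}\cdots t_d^{a_d}$. A Lie polynomial of degree $\ge2$ becomes, in each depth, a polynomial invariant under simultaneous translation of the $t_i$. The operator $\operatorname{ad}_x$ becomes multiplication by $t_0-t_d$.

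In $\Psi=\Phi^{-1}y\Phi$ we may assume $\langle\Phi,y\rangle=0$, after multiplying $\Phi$ on the left by some $\exp(cy)$. The condition in weight $<4$ then says that $\langle\Phi,x\rangle=\langle\Phi,xy\rangle=0$. The remaining equations are homogeneous.

These $\Phi$ are therefore the points of a connected graded quotient $\mathcal O$ of the shuffle algebra. Its tangent space in weight $n\ge3$ consists of the Lie polynomials $\psi$ of degree $n$ for which $[y,\psi]_\#$ is primitive.

Jarossay's embedding gives a surjection $\mathcal O\to\overline{\mathcal Z}{}^f$. In particular, $[y,\chi]_\#$ is primitive for every $\chi\in\mathfrak d_n$. By Lemma 1, it suffices to prove the converse.

**Lemma 8.** *If $\Omega$ is Lie of degree $m\ge2$ and $\Omega_\#$ is primitive, then*
$$\Omega=\sum_{k\ge0}\operatorname{ad}_x^k[y,\chi_k]\quad\text{with }\chi_k\in\mathfrak d_{m-1-k}.$$

*Proof.* We use induction on $m$. For $m=2$, the element $[x,y]_\#=T$ is not primitive, so $\Omega=0$.

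Let $m\ge3$. The $T^0$-coefficient of $\Omega_\#$ is $(L_yR_y\Omega)y$. By (4), $L_yR_y\Omega\in\mathfrak f_{m-1}$. Since $\kappa$ is onto, there is $\chi_0\in\mathfrak d_{m-1}$ such that $\Omega'=\Omega-[y,\chi_0]$ has no word that both begins and ends with $y$.

In each depth $d$, the polynomial of $\Omega'$ vanishes at $t_0=t_d=0$. By translation invariance it vanishes on $t_0=t_d$. So $\Omega'=[x,\Lambda]$, where every word of $\Lambda$ contains a $y$.

The reduced shuffle coproduct of $\Lambda$ commutes with $x\otimes1+1\otimes x$. It is therefore zero by Lemma 2, and $\Lambda$ is Lie. Finally, $\Omega'_\#=T\Lambda_\#$, so the induction hypothesis applies to $\Lambda$. ∎

Now let $\psi$ be a tangent vector of $\mathcal O$ of weight $n$. Apply Lemma 8 to $[y,\psi]$. Put $\psi_0=\chi_0-\psi$, and $\psi_k=\chi_k$ for $k\ge1$. Then
$$\sum_{k\ge0}\operatorname{ad}_x^k[y,\psi_k]=0.\tag{7}$$
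Applying $L_yR_y$ gives $L_y\psi_0=R_y\psi_0$.

Suppose that the $\psi_k$ are not all zero. Let $d$ be the least depth occurring in any of them, and let $P_k(t_0,\dots,t_d)$ encode the depth $d$ part of $\psi_k$. We have
$$P_k(0,t_1,\dots,t_d)=P_k(t_1,\dots,t_d,0).$$
For $k=0$ this was just shown, and for $k\ge1$ it follows from Proposition 4. By translation invariance, each $P_k$ is cyclically symmetric.

The depth $d+1$ part of (7), in variables $(a,t_1,\dots,t_d,b)$, now reads
$$\sum_k(a-b)^k\big(P_k(b,t_1,\dots,t_d)-P_k(a,t_1,\dots,t_d)\big)=0 .$$
Take the least $k$ with $P_k\ne0$, divide by $(a-b)^{k+1}$, and set $a=b$. This gives $\partial P_k/\partial t_0=0$. By cyclic symmetry $P_k$ is constant, so it encodes a nonzero multiple of $y^d$. That is not a Lie polynomial of degree $\ge3$, a contradiction.

Hence $\psi=\chi_0\in\mathfrak d_n$. ∎

## 7. Proof of Theorem C

Let $\partial_1$ be the derivation with $\partial_1x=xy=-\partial_1y$. By [HO, Theorem 4.3],
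$$y\,ш\,w-y*w=\partial_1w\qquad(w\in\mathfrak h^1).$$
The map $w\mapsto\partial_1w-(\partial_1(w^{\rm r}))^{\rm r}$ is a derivation. It sends each letter $c$ to $[c,e]$, so it telescopes:
$$\partial_1w-(\partial_1(w^{\rm r}))^{\rm r}=we-ew.\tag{8}$$

We also need the automorphism $\Theta=\sum_k\Theta_kt^k$ of $\mathfrak h[[t]]$ that fixes $e$ and sends $x$ to $x(1+ty)^{-1}$. It appears in [HO, Lemma 5.8], with $-t$ in place of $t$. Each $\Theta_k$ preserves $x\mathfrak hy$. A check on $x$ and $e$ shows that $\Theta$ commutes with $\partial_1$.

With $Q=(1-ty)^{-1}$, we have the identity [IKZ]
$$Q*v=Q\,ш\,\Theta(v)\qquad(v\in\mathfrak h^1).\tag{9}$$
To verify it, note that $Q\,ш\,v=Q\,\mu(v)$, where $\mu$ is the substitution $x\mapsto xQ$, $y\mapsto yQ$. Likewise $Q*v=Q\,\nu(v)$, where $\nu$ is the substitution $x\mapsto x$, $y\mapsto(1+tx)yQ$. Finally, $\mu\Theta$ and $\nu$ agree on $x$ and $e$.

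The quotient of $(\mathfrak h^0,ш)$ by the ideal in Theorem C surjects onto $\mathcal Z^f$. By Lemma 1 it suffices to compare tangent spaces. In weight 2 both are spanned by $[x,y]$. So let $\psi$ be Lie of degree $n\ge3$, with
$$\langle\psi,u*v\rangle=\langle\psi,y*v\rangle=0\qquad(u,v\in x\mathfrak hy).$$
We must show that $\psi\in\mathfrak d_n$.

Since $(\mathfrak h^1,*)=\mathfrak h^0[y]$ by [H], there is a primitive $\psi^*$ of weight $n$ that agrees with $\psi$ on $\mathfrak h^0$. Put $a=R_y\psi$, and write
$$\psi^*-ay=g=\gamma y .$$
Then $g$ is orthogonal to $\mathfrak h^0$. For $v\in x\mathfrak hy$ it is also orthogonal to $y*v$, which lies in $yv+\mathfrak h^0$. Hence $\gamma\in y^2\mathfrak h$.

If $g\in\mathbb Qy^n$, we are done. Otherwise, let $k\ge2$ be least such that $\langle g,y^kv\rangle\ne0$ for some $v\in x\mathfrak hy$. Then $\gamma\in y^k\mathfrak h$ and $\gamma^\dagger\in\mathfrak hy^k$. We derive a contradiction in two steps.

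**Step 1: $c(w):=\langle\gamma,y^kw\rangle$ vanishes for every word $w$ that begins and ends with $x$.**

Put $\varepsilon=(-1)^{n-1}$. For nonempty $w'\in\mathfrak h^1$ we have
$$\langle g,y*w'\rangle=-\langle\psi,y*w'\rangle=\langle\psi,\partial_1w'\rangle .$$
Also, $a-a^\dagger=\gamma^\dagger-\gamma$ by (3). Apply (8) to the word $yvy$, pair with $\psi$, and use Lemma 3(a). For every word $v$ this gives
$$\langle g,y*(yvy)\rangle-\varepsilon\langle g,y*(yv^{\rm r}y)\rangle=\langle\gamma-\gamma^\dagger,\ eyv+e\,ш\,(yv)\rangle.\tag{10}$$

Take $v=wy^{k-2}$. Every word in $eyv+e\,ш\,(yv)$ begins with at most two $y$'s and ends with at most $k-1$ of them. So $\gamma^\dagger$ contributes nothing.

- If $k\ge3$, the right side and the first term on the left both vanish. Then (10) reads $-\varepsilon k\,c(w^{\rm r})=0$.
- If $k=2$, then (10) reads $2c(w)-2\varepsilon c(w^{\rm r})=3c(w)$. Applying this to both $w$ and $w^{\rm r}$ gives $c(w)=-2\varepsilon c(w^{\rm r})=4c(w)$.

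In both cases $c=0$.

**Step 2: $\langle g,y^kwy^j\rangle=0$ for all such $w$ and all $j\ge1$.**

Let $v$ be a word in $x\mathfrak hy$. The only word in $y^k*v$ that begins with $y^k$ is $y^kv$. So (9) gives
$$\langle g,y^kv\rangle=-\langle\psi,y^k*v\rangle=-\langle\psi,\Theta_kv\rangle .$$
By Hoffman's relation, $\psi$ is orthogonal to $\partial_1(x\mathfrak hy)$. Therefore
$$\langle g,y^k\partial_1v\rangle=-\langle\psi,\partial_1\Theta_kv\rangle=0 .$$
Now $\partial_1(wy^j)$ equals $wy^{j+1}$ plus a combination of words in $x\mathfrak hy$ that end in at most $j$ letters $y$. The claim follows by induction on $j$, the case $j=1$ being Step 1.

Step 2 contradicts the choice of $k$. Hence $g\in\mathbb Qy^n$, and $\psi\in\mathfrak d_n$. ∎
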